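# Fibrewise Strichartz estimates and global existence for nonlinear Schrödinger equations on the product of a surface and a torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study nonlinear Schrödinger equations on $M=\Sigma\times\mathbb T^{d-2}$, $d\ge 3$, where $\Sigma$ is an arbitrary compact Riemannian surface, with or without boundary. We prove global existence of strong $H^1$ solutions for every defocusing, energy-subcritical nonlinearity. For $d=3$ this proves a conjecture of Burq, Gérard and Tzvetkov for all metrics which are the product of a surface with a circle. For $d\ge4$ it solves, on these manifolds, the higher dimensional problem which they left open. No information on the spectrum or the geodesic flow of $\Sigma$ is needed. The main ingredient is a Strichartz estimate with values in $L^\infty(\Sigma)$ which holds below the energy regularity.

## 1. Introduction

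Let $M$ be a compact Riemannian manifold of dimension $d\ge3$. We consider the Cauchy problem
$$
i\partial_tu+\Delta u=F(u),\qquad u|_{t=0}=u_0, \tag{1.1}
$$
where $F=\partial V/\partial\bar z$ and $V\in C^2(\mathbb C;\mathbb R)$ depends only on $|z|$. In particular $F(0)=0$. Say that a function $G$ on $\mathbb C$ is *of order* $p>0$ if, for some $0<\theta\le\min(1,p)$,
$$
|G(z)-G(z')|\le C|z-z'|^{\theta}(1+|z|+|z'|)^{p-\theta}. \tag{1.2}
$$
Such a function is $O((1+|z|)^p)$, and it is of every larger order. We assume that the real differential $F'$ is of order $\alpha-1$, for some $\alpha>1$. This covers $F(u)=|u|^{\alpha-1}u$ and all the smooth nonlinearities of degree $\alpha$ considered in [8].

The mass and the energy
$$
\int_M|u|^2,\qquad E(u)=\int_M|\nabla u|^2+\int_MV(u)
$$
are formally conserved. The basic question is whether (1.1) is well-posed in $H^1(M)$ throughout the subcritical range $\alpha<\frac{d+2}{d-2}$, as it is on $\mathbb R^d$.

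Bourgain [4] answered this question for $\mathbb T^3$. Burq, Gérard and Tzvetkov [8] answered it for $S^3$ and $S^2\times S^1$, and observed that the spheres may be replaced by Zoll manifolds. They conjectured that the same result holds on every compact three-manifold, and left the dimensions $d\ge4$ as an open problem. Some restriction is needed in high dimension, since uniform well-posedness in $H^1(S^6)$ fails for every $\alpha\in(1,2]$, see [6].

Later work reached the critical power on $\mathbb T^3$ [14, 17], on Zoll manifolds and $S^3$ [12, 21], on $S^2\times S^1$ [13], and on tori of any dimension [19, 20]. Quadratic equations on $S^4$ are treated in [10], and products of spheres and tori in [24]. All these results rest on a nearly explicit description of the spectrum.

Without such a description, the Strichartz estimates of [7] give local well-posedness in $H^s$ for $s>\frac d2-\frac1{\max(\alpha-1,2)}$. This threshold approaches $5/4$ when $d=3$ and $\alpha\to5$. Under nonpositive curvature these estimates have been improved, but only by logarithms [2, 15, 16].

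We show here that two dimensions of the manifold can be left completely arbitrary. Let $\Sigma$ be a smooth compact Riemannian surface. If $\partial\Sigma\neq\emptyset$, we impose the Dirichlet or the Neumann condition. Let $\mathbb T^n$, $n\ge1$, be a flat rectangular torus with arbitrary periods, and give
$$
M=\Sigma_x\times\mathbb T^n_y,\qquad d=n+2,
$$
the product metric. We write $H^s$ for the domain of $(1-\Delta)^{s/2}$. Thus $H^1=H^1_0(M)$ in the Dirichlet case, and $H^1=H^1(M)$ otherwise.

One assertion will use the additional hypothesis
$$
F\in C^2,\quad\text{and } F''\text{ is of order } p-1\text{ for some }1<p<\tfrac4{d-2}. \tag{1.3}
$$
For $d\le5$, it is satisfied by all the subcritical nonlinearities of [8], and by the subcritical powers with $\alpha>2$.

**Theorem 1.** *Let $M=\Sigma\times\mathbb T^{d-2}$, $d\ge3$. Assume that*
$$
\alpha<\frac{d+2}{d-2},\qquad V(z)\ge-C(1+|z|)^\beta\ \text{ for some }\beta<2+\frac4d .
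$$
*There is a space $X\subset C(\mathbb R;H^1)$ in which (1.1) has exactly one solution for each $u_0\in H^1$. This global solution conserves mass and energy, and has the following properties.*

1. *There is $\gamma>0$ such that, for every $T>0$ and all $u_0,v_0$ in a bounded subset of $H^1$,*
$$
\sup_{|t|\le T}\|u(t)-v(t)\|_{H^1}\le C\big(\|u_0-v_0\|_{H^1}+\|u_0-v_0\|_{L^2}^{\gamma}\big). \tag{1.4}
$$
*If (1.3) holds, the last term can be omitted, so the flow is Lipschitz on bounded sets.*

2. *If $u_0\in H^\sigma$ with $1\le\sigma\le2$, then $u(t)\in H^\sigma$ for all $t$. If $d=3$, $\partial\Sigma=\emptyset$ and $F$ is smooth, this holds for all $\sigma\ge1$, and smooth data give global smooth solutions.*

The space $X$ is a local version of a Bourgain space, defined in Section 3.

For $d=3$, Theorem 1 gives every conclusion of the main theorem of [8] on every product $\Sigma\times S^1$. It contains the cases $\mathbb T^3$ and $S^2\times S^1$, and it applies equally when $\Sigma$ is hyperbolic. To our knowledge, these are the first compact manifolds with chaotic geodesic flow on which the whole subcritical range is reached. We also know of no earlier non-flat compact example in dimension $d\ge5$.

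By uniqueness, symmetries of the data are preserved. Theorem 1 therefore descends to the quotients of $M$ by finite groups of isometries acting freely. Since $F$ is odd, odd or even reflection in $y$ also gives the theorem on every bounded cylinder $\Omega\times(0,\ell)\subset\mathbb R^3$ with smooth cross-section $\Omega$, under Dirichlet or Neumann conditions.

We do not prove the conjecture of [8] for general metrics: the product structure is essential here, and $S^3$ is not covered. Nor do we treat the critical power $\alpha=\frac{d+2}{d-2}$.

The proof starts from the identity $\frac{d+2}{d-2}=1+\frac4n$. The energy-critical power of $M$ is the mass-critical power of $\mathbb T^n$. If $H^1(\Sigma)$ were contained in $L^\infty(\Sigma)$, one could treat (1.1) as a vector-valued, mass-subcritical equation on the torus. This embedding just fails, and the Strichartz estimates on the torus lose a further $\varepsilon$ derivatives. The next theorem shows that the linear flow more than recovers both losses. Set
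$$
a_*=\frac{2(n+2)}{n}.
$$

**Theorem 2.** *For every $2\le a<a_*$ there are $\delta\in(0,1)$ and $C>0$ such that*
$$
\|e^{it\Delta}f\|_{L^a([0,1]\times\mathbb T^n;\,L^\infty(\Sigma))}\le C\|f\|_{H^{1-\delta}} . \tag{1.5}
$$
*The condition $a<a_*$ is necessary.*

For each $(t,y)$, the supremum over $\Sigma$ is attained at some point $x(t,y)$. These points form a set of codimension two in space-time, with no regularity at all. We show that a solution cannot concentrate on such a set, by applying the fractal restriction estimate of Du and Zhang [9] in small boxes where the metric is almost flat. This local gain is then combined with the estimates of Bourgain [4] and Bourgain–Demeter [5] on the torus. These are our only long-time input, and they are blind to the spectrum of $\Sigma$.

Several ingredients are borrowed.

- Treating a compact factor as a Hilbert space parameter is due to Tzvetkov and Visciglia [23]. They work on $\mathbb R^n\times Y$ and require more than $\frac12\dim Y$ derivatives in $Y$.
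- The decomposition into Galilean cubes is Bourgain's [4]. See [20] for its use with non-algebraic nonlinearities on tori.
- The doubling across the boundary follows [1, 3].
- The contraction in a weaker norm is Kato's [18], and the nonlinear interpolation argument goes back to Tartar [22].

Section 2 is devoted to Theorem 2. In Section 3 we introduce Bourgain spaces and reduce Theorem 1 to three nonlinear estimates, which are proved in Section 4.

## 2. Fibrewise Strichartz estimates

Write $A=-\Delta_\Sigma$ and $L=-\Delta=A-\Delta_y$. Let $(e_k)$ be an orthonormal basis of eigenfunctions of $A$. We set
$$
S_N=\mathbf 1_{[0,N^2]}(1+L),\qquad P_N=S_N-S_{N/2}.
$$
For a cube $Q\subset\mathbb R^n$, we denote by $\Pi_Q$ the projector onto the $y$-frequencies lying in $Q$. In a mixed norm $L^a_{t,y}L^c_x$, the norm in $x$ is taken first.

### 2.1. On the optimality of the estimate

In an interior chart, take $f=\phi(Nx,Ny)$ with $0\ne\phi\in C_0^\infty$. Then $\|f\|_{H^s}\le CN^{s-d/2}$ for $0\le s\le2$. For $|t|\le cN^{-2}$,
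$$
\|e^{it\Delta}f-f\|_{L^2}\le|t|\,\|Lf\|_{L^2}\le\tfrac12\|f\|_{L^2}.
$$
Hölder's inequality on the support of $f$ shows that the left side of (1.5) is at least $cN^{-(n+2)/a}$. Hence (1.5) requires $1-\delta\ge\frac d2-\frac{n+2}a$, which forces $a<a_*$.

The dimension of $\Sigma$ cannot be increased either. On $S^3\times\mathbb T^n$, the zonal harmonics of $S^3$ satisfy $\|Z_k\|_{L^\infty}\approx\|Z_k\|_{H^1}$, so (1.5) fails for every $a$.

### 2.2. Dispersion in the torus variables

We use the following result, [5, Theorem 2.4], which is due to [4] when $n=1$. If $g\in L^2(\mathbb T^n)$ has its frequencies in a cube of side $R\ge1$, then for every $\varepsilon>0$,
$$
\|e^{it\Delta_y}g\|_{L^{a_*}([0,1]\times\mathbb T^n)}\le C_\varepsilon R^\varepsilon\|g\|_{L^2}. \tag{2.1}
$$
By Galilean invariance, the constant does not depend on the centre of the cube.

**Lemma 2.1.** *For every cube $Q$ of side $R\ge1$ and every $\varepsilon>0$,*
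$$
\|e^{it\Delta}\Pi_Qf\|_{L^{a_*}([0,1]\times\mathbb T^n;\,L^2(\Sigma))}\le C_\varepsilon R^\varepsilon\|\Pi_Qf\|_{L^2(M)}.
$$

*Proof.* Expand $\Pi_Qf=\sum_ke_k(x)g_k(y)$. The eigenvalues of $A$ only contribute factors of modulus one, so
$$
\|e^{it\Delta}\Pi_Qf(\cdot,y)\|^2_{L^2(\Sigma)}=\sum_k|e^{it\Delta_y}g_k(y)|^2 .
$$
Take the $L^{a_*/2}_{t,y}$ norm, and use the triangle inequality and (2.1). ∎

### 2.3. A Euclidean estimate

In this subsection $\Delta$ is the Laplacian of $\mathbb R^d=\mathbb R^2_x\times\mathbb R^n_y$, and $B_R=[0,R]\times[-R,R]^d$ for $R\ge1$.

We recall [9, Corollary 1.7]. Let $1\le\nu\le d+1$. Let $\mathcal E$ be a union of lattice unit cubes in the ball of radius $R$ centred at the origin of $\mathbb R^{d+1}$, such that every ball of radius $s\ge1$ contains at most $C_0s^\nu$ of these cubes. If $\widehat g$ is supported in the unit ball, then
$$
\|e^{it\Delta}g\|_{L^2(\mathcal E)}\le C_{\varepsilon,C_0}\,R^{\frac{\nu}{2(d+1)}+\varepsilon}\|g\|_{L^2(\mathbb R^d)}. \tag{2.2}
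$$
Put $\kappa=\frac1{d+2}$.

**Lemma 2.2.** *If $K\ge1$ and $\widehat g$ is supported in the ball of radius $K$, then*
$$
\|e^{it\Delta}g\|_{L^2_{t,y}L^4_x(B_R)}\le CK^{1/2}R^{(1-\kappa)/2}\|g\|_{L^2}. \tag{2.3}
$$

*Proof.* Suppose first that $K=1$. We may assume that $R$ is an integer. Set $v=e^{it\Delta}g$, and divide $[0,R]\times[-R,R]^n$ into lattice unit cubes $\omega$. For each $\omega$, choose a lattice unit square $\omega'\subset[-R,R]^2$ such that the maximum of $|v|$ over $(t,y)\in\omega$, $x\in[-R,R]^2$, is attained with $x\in\omega'$.

Let $\mathcal E$ be the union of the cubes $\omega\times\omega'$. There is exactly one of them above each $\omega$. Hence a ball of radius $s\ge1$ contains at most $Cs^{n+1}$ of them, and (2.2) applies with $\nu=d-1$.

By the Sobolev inequality on each unit cube,
$$
\|v\|^2_{L^2_{t,y}L^\infty_x(B_R)}\le\sum_\omega\ \sup_{\omega\times\omega'}|v|^2\le C\sum_{|\mu|\le d}\|\partial^\mu_{t,x,y}v\|^2_{L^2(\mathcal E)} .
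$$
Each derivative of $v$ is a free solution with frequencies in the unit ball and $L^2$ norm at most $\|g\|_{L^2}$. Since $\frac{d-1}{2(d+1)}<\frac12-\kappa$, we obtain
$$
\|v\|_{L^2_{t,y}L^\infty_x(B_R)}\le CR^{\frac12-\kappa}\|g\|_{L^2}.
$$
Together with $\|v\|_{L^2(B_R)}\le R^{1/2}\|g\|_{L^2}$ and Hölder's inequality, this gives (2.3) for $K=1$.

In general, apply this to $v(t/K^2,x/K,y/K)$ on $B_{K^2R}$. The resulting constant is
$$
CK^{-\frac{n+3}2}K^{\frac{n+2}2}(K^2R)^{\frac{1-\kappa}2}\le CK^{\frac12}R^{\frac{1-\kappa}2}. \qquad ∎
$$

**Remark.** Any $\kappa>0$ would do. For $d=3$, one can replace (2.2) by Hölder's inequality and the classical $L^{10/3}$ Strichartz estimate, which give $\|v\|_{L^2(\mathcal E)}\le CR^{2/5}\|g\|_{L^2}$.

The next form of the estimate is stable under perturbation of the coefficients.

**Lemma 2.3.** *Let $v\in C^1([0,R];H^1(\mathbb R^d))$ and $G=(i\partial_t+\Delta)v$. Then*
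$$
\|v\|_{L^2_{t,y}L^4_x(B_R)}\le CR^{-\kappa/8}\Big(\|v\|_{L^2([0,R];H^1)}+R\,\|G\|_{L^2([0,R];H^{-1})}\Big).
$$

*Proof.* Split $v=v^\flat+v^\sharp$, where $v^\flat$ carries the spatial frequencies of size at most $K$. The embedding $H^{1/2}(\mathbb R^2)\subset L^4(\mathbb R^2)$ gives
$$
\|v^\sharp\|_{L^2_{t,y}L^4_x(B_R)}\le CK^{-1/2}\|v\|_{L^2([0,R];H^1)} .
$$
Choose $t_0\in[0,R]$ with $\|v(t_0)\|_{L^2}\le R^{-1/2}\|v\|_{L^2([0,R];L^2)}$, and write Duhamel's formula for $v^\flat$ from the time $t_0$. By (2.3) and Minkowski's inequality,
$$
\|v^\flat\|_{L^2_{t,y}L^4_x(B_R)}\le CK^{1/2}R^{(1-\kappa)/2}\Big(R^{-1/2}\|v\|_{L^2L^2}+KR^{1/2}\|G\|_{L^2H^{-1}}\Big).
$$
The choice $K=R^{\kappa/4}$ proves the lemma. ∎

### 2.4. Freezing the coefficients

We return to $M$. The Sobolev inequality on $\Sigma$ gives the following bound with $N^{1/2}$. The point is the gain of a power of $N$.

**Proposition 2.4.** *If $f=S_Nf$, then*
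$$
\|e^{it\Delta}f\|_{L^2([0,1]\times\mathbb T^n;\,L^4(\Sigma))}\le CN^{\frac12-\frac\kappa{16}}\|f\|_{L^2(M)} .
$$

*Proof.* We may assume that $N$ is large. Set $u=e^{it\Delta}f$ and $R=N^{1/2}$.

Suppose that $\Sigma$ has a boundary. In boundary normal coordinates the metric is $g_{11}(x_1,x_2)dx_1^2+dx_2^2$, $x_2\ge0$. Replacing $x_2$ by $|x_2|$ defines a Lipschitz metric on the double of $\Sigma$. Extend $u$ to the double, oddly in the Dirichlet case and evenly in the Neumann case. The extension belongs to $C^1(\mathbb R;H^1)$. It is a weak solution on the double, as one sees by splitting a test function into its even and odd parts.

So in all cases, in each of finitely many charts,
$$
i\varrho\,\partial_tu+\operatorname{div}_x(\mathsf a\nabla_xu)+\operatorname{div}_y(\varrho\nabla_yu)=0,
$$
where $\varrho=\sqrt{\det g}$ and $\mathsf a=\varrho g^{-1}$ are Lipschitz functions of $x$.

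Fix a point $(t_0,x_0,y_0)$. After a linear change of the $x$ coordinates, uniformly bounded together with its inverse, we have $g(x_0)=\mathrm{Id}$. On $B_R'=[0,R]\times[-2R,2R]^d$, define
$$
U(t,x,y)=u\Big(t_0+\frac t{N^2},\ x_0+\frac xN,\ y_0+\frac yN\Big).
$$
On this box the rescaled coefficients satisfy $|\varrho-1|+|\mathsf a-\mathrm{Id}|\le CR/N=C/R$. Therefore
$$
(i\partial_t+\Delta_{\mathbb R^d})U=G_0+\operatorname{div}G_1,\qquad |G_0|\le\frac CR|\partial_tU|,\quad |G_1|\le\frac CR|\nabla U| .
$$

Take $\chi\in C_0^\infty((-2R,2R)^d)$ equal to one on $[-R,R]^d$, with $|\nabla^j\chi|\le CR^{-j}$ for $j\le2$. For $v=\chi U$,
$$
(i\partial_t+\Delta_{\mathbb R^d})v=\chi G_0+\operatorname{div}(\chi G_1)-\nabla\chi\cdot G_1+2\nabla\chi\cdot\nabla U+U\Delta_{\mathbb R^d}\chi .
$$
The $L^2H^{-1}$ norm of the right side is at most $CR^{-1}\big\||U|+|\nabla U|+|\partial_tU|\big\|_{L^2(B'_R)}$. We apply Lemma 2.3 and undo the scaling. If $B$ and $B'$ are the images of $B_R$ and $B'_R$, we get
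$$
\|u\|_{L^2_{t,y}L^4_x(B)}\le CN^{1/2}R^{-\kappa/8}\,\Big\||u|+N^{-1}|\nabla u|+N^{-2}|\partial_tu|\Big\|_{L^2(B')} . \tag{2.4}
$$

Now cover $\Sigma$ by cells of size comparable to $R/N$, the torus by cubes of comparable size, and $[0,1]$ by intervals of length $R/N^2$. Do this so that each product of a cell, a cube and an interval lies in one box $B$, and the boxes $B'$ have bounded overlap. Since $\ell^2\subset\ell^4$,
$$
\|u(t,\cdot,y)\|^2_{L^4(\Sigma)}\le\sum_{\text{cells}}\|u(t,\cdot,y)\|^2_{L^4(\text{cell})} .
$$
We may therefore sum the squares of (2.4). Finally, for every $t$,
$$
\|u(t)\|_{L^2}+N^{-1}\|\nabla u(t)\|_{L^2}+N^{-2}\|\partial_tu(t)\|_{L^2}\le3\|f\|_{L^2}.
$$
As $R^{-\kappa/8}=N^{-\kappa/16}$, the proposition follows. ∎

### 2.5. End of the proof of Theorem 2

Elliptic regularity and the Gagliardo–Nirenberg inequalities on $\Sigma$ give, for $\phi\in D(A)$,
$$
\|\phi\|_{L^\infty}\le C\|\phi\|_{L^4}^{2/3}\|(1+A)\phi\|_{L^2}^{1/3},\qquad
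\|\phi\|_{L^\infty}\le C\|\phi\|_{L^2}^{1/2}\|(1+A)\phi\|_{L^2}^{1/2}.
$$
Let $f=S_Nf$ and $u=e^{it\Delta}f$. For every $(t,y)$, the function $\phi=u(t,\cdot,y)$ satisfies $\|(1+A)\phi\|_{L^2}\le N^2\|\phi\|_{L^2}$.

The first inequality, Hölder's inequality in $(t,y)$ and Proposition 2.4 yield, over the time interval $[0,1]$,
$$
\|u\|_{L^2_{t,y}L^\infty_x}\le CN^{1-\kappa/24}\|f\|_{L^2}.
$$
The second inequality and Lemma 2.1 yield
$$
\|u\|_{L^{a_*}_{t,y}L^\infty_x}\le C_\varepsilon N^{1+\varepsilon}\|f\|_{L^2}.
$$
Let $2\le a<a_*$. For $\varepsilon$ small enough, Hölder's inequality gives
$$
\|u\|_{L^a_{t,y}L^\infty_x}\le CN^{1-2\delta}\|f\|_{L^2}
$$
for some $\delta\in(0,1)$. Applying this to $P_Nf$ and summing over dyadic $N$ proves (1.5). ∎

## 3. Preliminaries to the proof of Theorem 1

### 3.1. Bourgain spaces

Define
$$
\|u\|_{X^{s,b}}=\|e^{-it\Delta}u(t)\|_{H^b(\mathbb R;H^s)},
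$$
and let $X^{s,b}_T$ be the space of restrictions to $[-T,T]$, with the quotient norm. For $b>1/2$ it embeds in $C([-T,T];H^s)$, uniformly in $T$. The space $X$ of Theorem 1 consists of the functions which belong to $X^{1,b}_T$ for every $T$, with $b$ as in Theorem 3 below.

We say that $u$ has *finite rank* if $u=S_Ku$ for some $K$. Such functions are dense in $X^{s,b}$.

The extension of minimal norm of an element of $X^{s,b}_T$ is obtained eigenfunction by eigenfunction. It is therefore linear, preserves finite rank, and does not depend on $s$. Using this extension, all the estimates below pass to the restriction spaces with the same constants.

For $0<b'<\frac12<b$, $b+b'<1$ and $T\le1$, we have the standard bounds (see [11] or [8, Section 3.2])
$$
\|e^{it\Delta}u_0\|_{X^{s,b}_T}\le C\|u_0\|_{H^s},\qquad
\Big\|\int_0^te^{i(t-t')\Delta}G(t')\,dt'\Big\|_{X^{s,b}_T}\le CT^{1-b-b'}\|G\|_{X^{s,-b'}} . \tag{3.1}
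$$

**Lemma 3.1.** *Let $2\le m<a_*$ and $2<q<a_*$. There are $\delta\in(0,1)$ and $b'\in(0,\frac12)$ such that, for all $b\in(\frac12,1]$, all $\varepsilon>0$ and all cubes $Q$ of side $R\ge1$,*
$$
\|u\|_{L^m_{t,y}L^\infty_x}\le C_b\|u\|_{X^{1-\delta,b}}, \tag{3.2}
$$
$$
\|\Pi_Qw\|_{L^q_{t,y}L^2_x}\le C_\varepsilon R^\varepsilon\|\Pi_Qw\|_{X^{0,b'}} . \tag{3.3}
$$
*Here the time variable ranges over $\mathbb R$.*

*Proof.* Write $u(t)=\frac1{2\pi}\int e^{it\tau}e^{it\Delta}\widehat v(\tau)\,d\tau$, where $v=e^{-it\Delta}u$. By Minkowski's inequality, Theorem 2 and the Cauchy–Schwarz inequality in $\tau$, the bound (3.2) holds on every unit time interval.

Let $(\psi_j)$ be a partition of unity in $t$ made of integer translates of one test function. Then $\sum_j\|\psi_ju\|^2_{X^{s,b}}\le C\|u\|^2_{X^{s,b}}$. Since $m\ge2$, we can sum over the intervals, which proves (3.2).

The same argument, starting from Lemma 2.1, shows that $\Pi_Q$ maps $X^{0,b_0}$ into $L^{a_*}_{t,y}L^2_x$ with norm $O(R^\varepsilon)$, for every $b_0\in(\frac12,1]$. It also maps $X^{0,0}$ into $L^2_{t,y}L^2_x$. Write $\frac1q=\frac\vartheta{a_*}+\frac{1-\vartheta}2$ with $0<\vartheta<1$. Complex interpolation gives (3.3) with $b'=\vartheta b_0$, and $b'<\frac12$ if $b_0$ is close enough to $\frac12$. ∎

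### 3.2. Reduction to nonlinear estimates

Fix $\psi\in C_0^\infty(\mathbb R_t)$ equal to one on $[-1,1]$. We write $F'(u)w=\partial_zF(u)\,w+\partial_{\bar z}F(u)\,\bar w$.

**Theorem 3.** *Let $\alpha<\frac{d+2}{d-2}$. There are $0<b'<\frac12<b$, with $b+b'<1$, and $\gamma>0$ with the following property. If $\|u\|_{X^{1,b}}\le\rho$ and $\|v\|_{X^{1,b}}\le\rho$, and if $w$ has finite rank, then*
$$
\|\psi F'(u)w\|_{X^{0,-b'}}\le C_\rho\|w\|_{X^{0,b}}, \tag{3.4}
$$
$$
\|\psi(F(u)-F(v))\|_{X^{0,-b'}}\le C_\rho\|u-v\|_{X^{0,b}}, \tag{3.5}
$$
$$
\|\psi(F(u)-F(v))\|_{X^{1,-b'}}\le C_\rho\Big(\|u-v\|_{X^{1,b}}+\|u-v\|_{X^{0,b}}^\gamma\Big). \tag{3.6}
$$
*Under (1.3), the last term of (3.6) can be omitted.*

**Proposition 3.2.** *Theorem 3 implies Theorem 1.*

*Proof.* **Local theory.** Let the data range in a bounded subset of $H^1$, and consider the map
$$
u\longmapsto e^{it\Delta}u_0-i\int_0^te^{i(t-t')\Delta}F(u(t'))\,dt'.
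$$
Choose $\rho$ large and then $T$ small, depending only on this bounded set. By (3.1) and (3.6) with $v=0$, the map preserves the closed ball of radius $\rho$ in $X^{1,b}_T$. By (3.5), it contracts the $X^{0,b}_T$ distance by a factor $\frac12$. The ball is complete for this distance, by weak compactness, so there is a fixed point $u$. Since $F(u)\in C([-T,T];H^{-1})$, this fixed point solves (1.1).

Estimate (3.5), used on short enough intervals, also gives uniqueness in the whole space $X^{1,b}_T$. For two solutions in the ball, (3.5) and then (3.6) give, after decreasing $T$,
$$
\|u-v\|_{X^{0,b}_T}\le C\|u_0-v_0\|_{L^2},\qquad
\|u-v\|_{X^{1,b}_T}\le C\big(\|u_0-v_0\|_{H^1}+\|u_0-v_0\|_{L^2}^\gamma\big). \tag{3.7}
$$
Under (1.3), the last term is absent.

**Conservation laws.** The same contraction argument, with the same $\rho$ and $T$, solves the Galerkin equations
$$
i\partial_tu_K+\Delta u_K=S_KF(u_K),\qquad u_K(0)=S_Ku_0 .
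$$
These ordinary differential equations conserve mass and energy. By (3.1) and (3.5),
$$
\|u-u_K\|_{X^{0,b}_T}\le C\|(1-S_K)u_0\|_{L^2}+C\|(1-S_K)\psi F(u)\|_{X^{0,-b'}}\le \frac{C_\rho}K .
$$
Thus $u_K(t)\to u(t)$ strongly in $L^2$ and weakly in $H^1$. The convergence is also strong in $L^{\alpha+1}$, because $\alpha+1<\frac{2d}{d-2}$. It follows that the mass of $u$ is conserved and that $E(u(t))\le E(u_0)$. Solving backwards from the time $t$ and using uniqueness gives the reverse inequality.

**Global existence.** Since $\beta<2+\frac4d$, the Gagliardo–Nirenberg inequality gives
$$
\int_MV(u)\ge-\tfrac12\|\nabla u\|^2_{L^2}-C(\|u\|_{L^2}).
$$
So $\|u(t)\|_{H^1}$ is bounded in terms of $\|u_0\|_{H^1}$, and the local construction can be iterated with a fixed time step. Iterating the two inequalities (3.7) proves the first assertion of Theorem 1.

**Regularity.** It suffices to work on one time step. We first claim that, for $\phi$ in a bounded subset of $H^1$,
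$$
\|F(\phi)\|_{L^2}\le\tfrac12\|\Delta\phi\|_{L^2}+C . \tag{3.8}
$$
Indeed $H^s\subset L^{2\alpha}$ for $s=\frac{d(\alpha-1)}{2\alpha}$. If $s\le1$, the claim is immediate. If $s>1$, subcriticality is exactly the inequality $\alpha(s-1)<1$. Then $s<2$, and interpolation gives $\|\phi\|^\alpha_{L^{2\alpha}}\le C\|\phi\|_{H^2}^{\alpha(s-1)}$, which implies (3.8).

Let $u_0\in H^2$. The function $w=\partial_tu_K$ has finite rank and solves
$$
i\partial_tw+\Delta w=S_K\big(F'(u_K)w\big).
$$
By (3.1), (3.4) and (3.8), for $T$ small depending only on $\rho$,
$$
\sup_{|t|\le T}\|w(t)\|_{L^2}\le C\|w(0)\|_{L^2}\le C(1+\|u_0\|_{H^2}).
$$
The equation for $u_K$ and (3.8) then bound $\Delta u_K$ in $L^2$. Letting $K\to\infty$, we obtain
$$
\sup_{|t|\le T}\|u(t)\|_{H^2}\le C_\rho(1+\|u_0\|_{H^2}). \tag{3.9}
$$

Now let $u_0\in H^\sigma$ with $1<\sigma<2$, and let $u^N$ solve (1.1) with data $S_Nu_0$. By (3.7) and (3.9),
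$$
\begin{aligned}
\|P_Nu(t)\|_{L^2}&\le\|u(t)-u^N(t)\|_{L^2}+CN^{-2}\|u^N(t)\|_{H^2}\\
&\le C\|(1-S_N)u_0\|_{L^2}+CN^{-2}\big(1+\|S_Nu_0\|_{H^2}\big).
\end{aligned}
$$
Multiply by $N^\sigma$ and take the $\ell^2$ norm over dyadic $N$. Since $0<\sigma<2$, this gives $\|u(t)\|_{H^\sigma}\le C(1+\|u_0\|_{H^\sigma})$.

Finally, suppose that $d=3$, $\partial\Sigma=\emptyset$, $F$ is smooth and $\sigma>2$. The classical local $H^\sigma$ solution continues as long as it stays bounded, because
$$
\|F(u)\|_{H^\sigma}\le C(\|u\|_{L^\infty})\|u\|_{H^\sigma}.
$$
By (3.9) and the embedding $H^2\subset L^\infty$, our solution $u$ is bounded on every finite time interval. The two solutions coincide, by the $L^2$ energy estimate for their difference. Hence $u(t)\in H^\sigma$ for all $t$. ∎

## 4. Nonlinear estimates

We first fix the exponents. Choose $p$ with
$$
\max\Big(\alpha-1,\frac4{n+2}\Big)<p<\frac4n .
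$$
If (1.3) is assumed, we take $p$ at least as large as the exponent appearing there. Since $\frac4n\cdot\frac{n+2}2=a_*$, we can choose $r>\frac{n+2}2$ with $pr<a_*$. Set
$$
m=pr,\qquad \frac2q+\frac1r=1 .
$$
Then $2<m<a_*$ and $2<q<a_*$. Let $\delta$ and $b'$ be given by Lemma 3.1, and fix $b\in(\frac12,1-b')$.

### 4.1. Multiplication by a potential

Let $\tau_h$ denote translation by $h\in\mathbb R^n$ in the variable $y$. For $a\ge1$ and $0<\eta\le1$, define
$$
\|W\|_{\mathcal B^{a,\eta}}=\|W\|_{L^a_{t,y}L^\infty_x}+\sup_{h\ne0}|h|^{-\eta}\|\tau_hW-W\|_{L^a_{t,y}L^\infty_x}.
$$
No regularity in $t$ or in $x$ is required.

**Lemma 4.1.** *Let $\eta\in(0,1]$, $W\in\mathcal B^{r,\eta}$, and let $w_1,w_2$ have finite rank. Then*
$$
\Big|\int_{\mathbb R\times M}W\,w_1\overline{w_2}\Big|\le C\|W\|_{\mathcal B^{r,\eta}}\|w_1\|_{X^{0,b'}}\|w_2\|_{X^{0,b'}},
$$
$$
\Big|\int_{\mathbb R\times M}W\,\nabla w_1\cdot\nabla\overline{w_2}\Big|\le C\|W\|_{\mathcal B^{r,\eta}}\|w_1\|_{X^{1,b'}}\|w_2\|_{X^{1,b'}} .
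$$
*The same bounds hold if $w_1$ is replaced by $\overline{w_1}$ in the integrals.*

*Proof.* Let $(D,s)$ stand for $(\mathrm{Id},0)$ or $(\nabla,1)$. For every cube $Q$ of side $R\ge1$,
$$
\|D\Pi_Qw\|_{L^q_{t,y}L^2_x}\le C_\varepsilon R^\varepsilon\|\Pi_Qw\|_{X^{s,b'}} . \tag{4.1}
$$
For $s=0$ this is (3.3). For $s=1$, observe that for every $(t,y)$,
$$
\|\nabla_x\Pi_Qw(t,\cdot,y)\|_{L^2(\Sigma)}=\|A^{1/2}\Pi_Qw(t,\cdot,y)\|_{L^2(\Sigma)} .
$$
Then apply (3.3) to $A^{1/2}w$ and to the $\partial_{y_j}w$. The operators $A^{1/2}$ and $\partial_{y_j}$ commute with $L$ and $\Pi_Q$, and they map $H^1$ into $L^2$.

Let $W=\sum_RW^{(R)}$, $R=1,2,4,\dots$, be a smooth Littlewood–Paley decomposition in $y$ alone, so that $W^{(R)}$ has $y$-frequencies of size at most $2R$. For $R\ge2$,
$$
W^{(R)}=\int_{\mathbb R^n} R^nk(Rh)\,(\tau_hW-W)\,dh,
$$
where $k$ is a fixed Schwartz function of integral zero. Hence, for all $R\ge1$,
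$$
\|W^{(R)}\|_{L^r_{t,y}L^\infty_x}\le CR^{-\eta}\|W\|_{\mathcal B^{r,\eta}} .
$$
Only finitely many $R$ contribute to the integrals, since $w_1$ and $w_2$ have finite rank.

For each $R$, partition $\mathbb R^n$ into cubes of side $R$. The metric does not depend on $y$. So the integral of $W^{(R)}\,D\Pi_{Q_1}w_1\cdot\overline{D\Pi_{Q_2}w_2}$ vanishes unless $\operatorname{dist}(Q_1,Q_2)\le2R$. When $w_1$ is conjugated, the condition is $\operatorname{dist}(-Q_1,Q_2)\le2R$. In both cases each cube interacts with a bounded number of cubes.

By Hölder's inequality and (4.1), the contribution of $W^{(R)}$ is at most
$$
CR^{2\varepsilon-\eta}\|W\|_{\mathcal B^{r,\eta}}\sum_{(Q_1,Q_2)}\|\Pi_{Q_1}w_1\|_{X^{s,b'}}\|\Pi_{Q_2}w_2\|_{X^{s,b'}},
$$
where the sum runs over the interacting pairs. By the Cauchy–Schwarz inequality and orthogonality, this sum is at most $C\|w_1\|_{X^{s,b'}}\|w_2\|_{X^{s,b'}}$. Take $\varepsilon=\eta/4$ and sum over $R$. ∎

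The gain $\delta$ in Theorem 2 supplies exactly the regularity that Lemma 4.1 requires.

**Lemma 4.2.** *We have $\|u\|_{\mathcal B^{m,\delta}}\le C\|u\|_{X^{1,b}}$. Moreover, let $G$ be of order $p'\le p$, with exponent $\theta$ in (1.2). If $\|u\|_{X^{1,b}}\le\rho$ and $\|v\|_{X^{1,b}}\le\rho$, then*
$$
\|\psi G(u)\|_{\mathcal B^{m/p',\,\theta\delta}}\le C_\rho,\qquad
\|\psi(G(u)-G(v))\|_{L^{m/p'}_{t,y}L^\infty_x}\le C_\rho\|u-v\|^{\theta\delta}_{X^{0,b}} . \tag{4.2}
$$

*Proof.* The first assertion follows from (3.2) and the multiplier bound
$$
\|\tau_hu-u\|_{X^{1-\delta,b}}\le C|h|^\delta\|u\|_{X^{1,b}} .
$$
Next, take the supremum over $x$ in (1.2) and use Hölder's inequality in $(t,y)$. Since $\psi$ has compact support,
$$
\|\psi(G(u)-G(v))\|_{L^{m/p'}_{t,y}L^\infty_x}\le C\|u-v\|^\theta_{L^m_{t,y}L^\infty_x}\Big(1+\|u\|_{L^m_{t,y}L^\infty_x}+\|v\|_{L^m_{t,y}L^\infty_x}\Big)^{p'-\theta}.
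$$
The choices $v=0$ and $v=\tau_hu$ give the first bound in (4.2). The second follows from (3.2) and
$$
\|u-v\|_{X^{1-\delta,b}}\le\|u-v\|^\delta_{X^{0,b}}\|u-v\|^{1-\delta}_{X^{1,b}} . \qquad ∎
$$

### 4.2. Proof of Theorem 3

The differential $F'$ is of order $p$, with some exponent $\theta$, and $m/p=r$. By Lemma 4.2, the functions $\psi\,\partial_zF(u)$ and $\psi\,\partial_{\bar z}F(u)$ are bounded by $C_\rho$ in $\mathcal B^{r,\theta\delta}$. The first estimate of Lemma 4.1 and duality then give (3.4).

It is enough to prove (3.5) and (3.6) when $u$ and $v$ have finite rank. Indeed $S_Ku\to u$ in $X^{1,b}$, so $\psi F(S_Ku)\to\psi F(u)$ in $C(\mathbb R;H^{-1})$, and the norms on the left sides are weakly lower semicontinuous.

Set $w=u-v$. Since
$$
F(u)-F(v)=\int_0^1F'(v+\lambda w)\,w\;d\lambda ,
$$
estimate (3.5) follows from (3.4).

We turn to (3.6). For each $t$, the functions $F(u)$ and $F(v)$ belong to the form domain $H^1$. In the Dirichlet case this uses $F(0)=0$. By duality, we must bound
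$$
\int\psi\,(F(u)-F(v))\,\overline\phi+\int\psi\,\nabla(F(u)-F(v))\cdot\nabla\overline\phi
$$
for $\phi$ of finite rank with $\|\phi\|_{X^{1,b'}}\le1$. The first integral is controlled by (3.5). For the second, write
$$
\nabla(F(u)-F(v))=F'(u)\nabla w+\big(F'(u)-F'(v)\big)\nabla v .
$$
By the second estimate of Lemma 4.1, the term $F'(u)\nabla w$ contributes at most $C_\rho\|w\|_{X^{1,b}}$. The other term contributes at most
$$
C_\eta\,\rho\,\|W\|_{\mathcal B^{r,\eta}},\qquad W=\psi\big(F'(u)-F'(v)\big),
$$
for any $\eta\in(0,1]$. Take $\eta=\theta\delta/2$. By the two bounds in (4.2),
$$
\|W\|_{\mathcal B^{r,\theta\delta/2}}\le C\|W\|^{1/2}_{L^r_{t,y}L^\infty_x}\|W\|^{1/2}_{\mathcal B^{r,\theta\delta}}\le C_\rho\|w\|^{\theta\delta/2}_{X^{0,b}} .
$$
This proves (3.6) with $\gamma=\theta\delta/2$.

Assume finally (1.3), so that $F''$ is of order $p-1$ with some exponent $\theta'$. Then
$$
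W=\int_0^1\psi F''(v+\lambda w)\,w\;d\lambda .
$$
By Lemma 4.2, the factor $\psi F''(v+\lambda w)$ is boundBy Lemma 4.2, the factor $\psi F''(v+\lambda w)$ is bounded by $C_\rho$ in $\mathcal B^{m/(p-1),\,\theta'\delta}$, and $\|w\|_{\mathcal B^{m,\delta}}\le C\|w\|_{X^{1,b}}$. Since $\frac{p-1}m+\frac1m=\frac1r$, Hölder's inequality and the product rule for the differences $\tau_h-1$ give
$$
\|W\|_{\mathcal B^{r,\theta'\delta}}\le C_\rho\|w\|_{X^{1,b}} .
$$
So (3.6) holds without its last term. This completes the proof of Theorem 3, and hence of Theorem 1. ∎
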